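\documentclass[11pt,oneside]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{claim}{Claim}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\mr}{\operatorname{mr}}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\Res}{\ensuremath{\mathrm{Res}(\oplus)}}
\newcommand{\Hit}{\ensuremath{\mathrm{Hitting}(\oplus)}}
\newcommand{\PT}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\QP}{\mathrm{QP}}

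\title{Hardness Results for Automating\\ Tree-Like Resolution over Parities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of finding short refutations in tree-like resolution over parities, the proof system of
backtracking algorithms that branch on linear equations modulo two. We prove that, for some $\varepsilon>0$, it is
$\NP$-hard to distinguish unsatisfiable 3-CNFs of length $N$ that have refutations of depth $O(\log N)$, and thus of
polynomial size, from those that need size $2^{N^{\varepsilon}}$. Hence the system is automatable if and only if
$\PT=\NP$. Moreover, unlike tree-like resolution, it is not automatable in quasi-polynomial time unless all of $\NP$
can be solved in quasi-polynomial time. The same reduction gives these lower bounds for hitting formulas over parities
and for unary Nullstellensatz over $\pm1$ variables.
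\end{abstract}

\section{Introduction}\label{sec:intro}

A backtracking algorithm for satisfiability picks a variable, tries both of its values, and abandons a branch once a
clause is falsified. On an unsatisfiable formula its search tree is a tree-like resolution refutation. Such algorithms
handle parity constraints badly, and a natural remedy is to let them branch on the sum modulo two of any set of
variables. The search tree then becomes a parity decision tree. Itsykson and Sokolov~\cite{IS20} studied these
algorithms and identified their proof system as the tree-like fragment of \emph{resolution over parities}, \Res.
Resolution over parities has since become a central system in proof complexity (see Braun~\cite{B26} for a recent lower
bound) and a basis for solvers (Beame and Sun~\cite{BS26}).

A short refutation is of use to a solver only if it can be found. Following Bonet, Pitassi and Raz~\cite{BPR00}, a
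proof system is called \emph{automatable} if refutations can be found in time polynomial in the length of the formula
and the size of its smallest refutation. Tree-like resolution comes close to having this property: Beame and
Pitassi~\cite{BP96} automate it in quasi-polynomial time, by a recursion that tries every possible first query. With
parities there are exponentially many first queries. This does not by itself rule out an algorithm, since Gaussian
elimination also searches exponentially many parities at once.

We settle the question for tree-like \Res{} by determining whether it can be automated
\begin{itemize}
\item in polynomial time, and
\item in quasi-polynomial or sub-exponential time.
\end{itemize}
In each case the answer is no, unless every problem in $\NP$ can be solved in time of the same kind.

\subsection*{Previous Work}

Atserias and M\"uller~\cite{AM20} proved that general resolution is $\NP$-hard to automate, with a gap between
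polynomial and exponential size. Their approach was extended to cutting planes~\cite{GKMP20}, to Nullstellensatz and
polynomial calculus over $\{0,1\}$ variables~\cite{RGNPRS21}, to $k$-DNF resolution~\cite{G24}, and to OBDD
proofs~\cite{IR22}. The short refutations in these reductions are not tree-like \Res{} refutations, so the results do
not apply to our system.

The closest earlier results concern weaker tree-like systems. Alekhnovich and Razborov~\cite{AR08} ruled out automating
tree-like resolution under an assumption from parameterized complexity. De~Rezende~\cite{R21}, and Carenini and
de~Rezende~\cite{CR25}, obtained quasi-polynomial lower bounds for automating tree-like resolution and tree-like
$k$-DNF resolution from versions of the Exponential Time Hypothesis, which has since been refuted (see~\cite{MIT26}).
Both systems are automatable in quasi-polynomial time~\cite{BP96,AB04}. So, unless $\NP$ is in quasi-polynomial time,
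a reduction whose easy formulas have short tree-like resolution refutations cannot produce more than a quasi-polynomial
gap. We know of no earlier proof that tree-like \Res{} is $\NP$-hard to automate, and of no earlier result that excludes
a quasi-polynomial algorithm for it.

\subsection*{Our Results and Techniques}

Our main result, Theorem~\ref{thm:main}, is a deterministic polynomial-time reduction from SAT to unsatisfiable 3-CNFs.
A satisfiable input yields a formula of length $N$ with a parity decision tree of depth $O(\log N)$. An unsatisfiable
input yields a formula all of whose tree-like \Res{} refutations have size at least $2^{N^\varepsilon}$. The
consequences for automatability are Corollaries~\ref{cor:poly} and~\ref{cor:subexp}.

We start from a linear space of matrices in which the members of one affine hyperplane are \emph{marked}. It is
$\NP$-hard to tell whether some marked matrix has rank at most one or all of them have polynomially large rank. This
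follows quickly from the polynomial inapproximability of the nearest codeword problem, proved by OpenAI~\cite{O26},
which is the only deep result that we import.

Our formula computes the values $p^{\top}Wq$, for all $W$ in the space, in two different ways, and asserts that the two
results differ for the marked $W$. If a marked matrix factors as $uv^{\top}$, then the two queries $\ip up$ and $\ip vq$
make both computations linear, and binary search finds an error. Thus the $\NP$ witness is the choice of the first two
parities in the tree.

For the lower bound, we hide an odd number of errors among many copies of a gadget and average over everything else.
When all marked matrices have large rank, a parity that is sensitive to about half of the copies has exponentially small
bias. A small tree would therefore give a low-degree approximation of a function that has none. The tools here are
classical: the Fourier $\ell_1$ bound for parity decision trees of Kushilevitz and Mansour~\cite{KM93}, small-bias
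sets~\cite{AGHP92}, and the symmetrization of Minsky and Papert~\cite{MP69}. Passing from discrepancy to approximate
degree is in the spirit of Sherstov's pattern matrix method~\cite{S11}, and planting several indistinguishable errors
is an idea familiar from critical block sensitivity~\cite{GP18}.

\subsection*{Outline}

Section~\ref{sec:prelim} collects definitions and standard facts, and Section~\ref{sec:rank} treats the rank problem.
Section~\ref{sec:reduction} gives the reduction and its analysis for formulas whose literals are linear equations.
Section~\ref{sec:3cnf} passes to 3-CNFs and to two related proof systems. Section~\ref{sec:subexp} deals with larger
running times, and Section~\ref{sec:conclusion} discusses the limits of the method.

\section{Preliminaries}\label{sec:prelim}

Vectors and matrices are over $\F$, and $\ip xy=\sum_i x[i]\,y[i]$. We write $[n]=\{1,\dots,n\}$, and $|x|$ for the
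Hamming weight of a vector $x$. Logarithms have base two.

\begin{definition}
A \emph{linear clause} is a disjunction of equations $f=f'$ between affine forms over $\F$. Its \emph{width} is the
number of equations. A \emph{linear CNF} is a conjunction of linear clauses. The \emph{defect} of the equation $f=f'$ is
the form $f+f'$, which takes the value $1$ exactly when the equation fails.
\end{definition}

An ordinary CNF is a linear CNF with one variable in each equation. The \emph{length} of a formula is the number of bits
in its encoding.

\begin{definition}[Itsykson and Sokolov~\cite{IS20}]
A \Res{} \emph{refutation} of a linear CNF derives the empty clause from its clauses by two rules: from $C\vee(f=0)$ and
$C'\vee(f=1)$ derive $C\vee C'$, and from $C$ derive any linear clause that $C$ implies. It is \emph{tree-like} if each
line is used at most once. Its \emph{size} is the number of lines.
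\end{definition}

\begin{definition}
A \emph{parity decision tree} for a linear CNF $F$ is a binary tree whose inner nodes query the values of affine forms
and whose leaves are labeled by clauses of $F$, such that every assignment falsifies the label of the leaf it reaches.
\end{definition}

\begin{lemma}[Itsykson and Sokolov~\cite{IS20}]\label{lem:trees}
A tree-like refutation of size $S$ gives a parity decision tree with at most $S$ leaves. A parity decision tree with $S$
leaves gives a tree-like refutation of size at most $3S$.
\end{lemma}
\begin{proof}
Given a refutation, walk from the empty clause towards the clauses of $F$, always staying on a falsified line and
querying $f$ at each use of the first rule. Given a tree, attach to each node the clause that negates the answers on its
path. The clause of a leaf is implied by its label, and the clause of an inner node follows from those of its children
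by the first rule.
\end{proof}

We shall repeatedly use \emph{binary search} in the following form. Suppose that $f_1+\dots+f_r=1$ on all assignments
reaching some node, where the $f_i$ are affine forms. Querying the sum of half of the remaining forms $\lceil\log
r\rceil$ times identifies an index $i$ with $f_i=1$.

Every function $h:\F^V\to\mathbb{R}$ has a Fourier expansion $h=\sum_\varphi \hat h(\varphi)(-1)^{\varphi}$, where
$\varphi$ ranges over the linear forms. Put $\|h\|=\sum_\varphi|\hat h(\varphi)|$. This norm is submultiplicative, and
it does not increase when linear forms are substituted for variables. The indicator of an affine subspace of codimension
$r$ has $2^r$ nonzero coefficients, each equal to $\pm2^{-r}$, so its norm is $1$. Our lower bound concerns the
following measure.

\begin{definition}
A \emph{decomposition} for an unsatisfiable linear CNF $F$ is a family of real functions $h_C$, one for each clause $C$,
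such that $\sum_C h_C=1$ everywhere and $h_C(x)=0$ whenever $x$ satisfies $C$. Its \emph{weight} is $\sum_C\|h_C\|$. We
denote the least weight of a decomposition by $\omega(F)$.
\end{definition}

\begin{lemma}\label{lem:weight}
Every parity decision tree for $F$ has at least $\omega(F)$ leaves. Hence every tree-like \Res{} refutation of $F$ has
size at least $\omega(F)$.
\end{lemma}
\begin{proof}
The assignments that reach a given leaf form an affine subspace or the empty set. Let $h_C$ be the sum of the indicators
of these sets over the leaves labeled $C$. This is a decomposition whose weight is at most the number of leaves. The
second statement follows from Lemma~\ref{lem:trees}.
\end{proof}

\begin{lemma}[Alon, Goldreich, H{\aa}stad and Peralta~\cite{AGHP92}]\label{lem:smallbias}
Let $\eta=1/32$ and $\ell=2\lceil\log(32n)\rceil$. In time polynomial in $n$ one can construct vectors $g_z\in\F^n$, for
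$z\in\{0,1\}^\ell$, such that
\[
  \Bigl|\E_z\,(-1)^{\ip{v}{g_z}}\Bigr|\le\eta\qquad\text{for every nonzero }v\in\F^n.
\]
\end{lemma}
\begin{proof}
View $z$ as a pair $(x,y)$ of elements of the field of order $2^{\ell/2}$, and put
$g_z[i]=\operatorname{Tr}(x^{i-1}y)$. Averaging over $y$ shows that the expectation equals the probability that
$\sum_i v[i]x^{i-1}=0$. This is less than $n/2^{\ell/2}\le\eta$.
\end{proof}

\begin{definition}
A proof system is \emph{automatable in time $\tau$} if there is an algorithm that, given an unsatisfiable CNF of length
$N$ whose smallest refutation has size $S$, outputs a refutation within $\tau(N+S)$ steps. It is \emph{automatable} if
$\tau$ can be taken to be a polynomial.
\end{definition}

\section{The Affine Rank Problem}\label{sec:rank}

\begin{definition}
An \emph{instance of order $n$} is a tuple $\cW=(W_1,\dots,W_m;\lambda)$, where $W_j\in\F^{n\times n}$ and
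$\lambda\in\F^m$ is nonzero. For $c\in\F^m$ put $W_c=\sum_j c[j]\,W_j$. The \emph{mark} of $c$ is $\ip c\lambda$, and
$c$ is \emph{marked} if its mark is $1$. We define
\[
  \mr(\cW)=\min\{\rank W_c : c\text{ is marked}\}.
\]
\end{definition}

Rank gaps for \emph{all} nonzero matrices of a space are studied by Guruswami, Ren and Tang~\cite{GRT26}. Our problem
says nothing about unmarked matrices, and many of them will have rank one. This makes hardness easy to derive from the
next theorem, but the reduction in Section~\ref{sec:reduction} has to tolerate those matrices.

\begin{theorem}[OpenAI~{\cite[Chapter~7, Corollary~15]{O26}}; see also Gao~\cite{Gao26}]\label{thm:ncp}
Let $\gamma=1/200$. Given a binary matrix $H$ with $\nu$ columns, a vector $b$ and a positive integer $k$, it is
$\NP$-hard under deterministic polynomial-time reductions to distinguish between the following cases:
\begin{itemize}
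\item some $x$ with $Hx=b$ has $|x|\le k$;
\item every $x$ with $Hx=b$ has $|x|>\nu^{\gamma}k$.
\end{itemize}
\end{theorem}

This is the syndrome form of the binary nearest codeword problem. Only the fact that $\gamma$ is a positive constant
matters below.

\begin{lemma}\label{lem:rank}
Fix a constant $n_0$. There is a polynomial-time reduction that maps a CNF $\theta$ to an instance $\cW$ of order
$n\ge n_0$ with $m\le n^2+1$, together with an integer $\rho$ satisfying $n^{\gamma/2}\le\rho\le n$, such that
$\mr(\cW)\le1$ if $\theta$ is satisfiable and $\mr(\cW)\ge\rho$ otherwise.
\end{lemma}
\begin{proof}
Map $\theta$ to $(H,b,k)$ by Theorem~\ref{thm:ncp}. We may replace $k$ by $\min(k,\nu)$. Put $n=k\nu\le\nu^2$ and
$\rho=\lceil\nu^\gamma\rceil$. View an $n\times n$ matrix $W$ as a $k\times k$ array of $\nu\times\nu$ blocks, and let
$x(W)\in\F^\nu$ be the sum of the diagonals of its $k$ diagonal blocks. Consider the linear space of all pairs
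$(W,\beta)\in\F^{n\times n}\times\F$ such that
\begin{enumerate}
\item[(i)] each diagonal block of $W$ is a diagonal matrix, and
\item[(ii)] $H\,x(W)=\beta b$.
\end{enumerate}
Compute a basis $(W_1,\lambda[1]),\dots,(W_m,\lambda[m])$ of this space. The matrices $W_c$ with $c$ marked are exactly
the $W$ for which $(W,1)$ satisfies (i) and (ii).

Suppose that $Hx=b$ and $|x|\le k$. Write $x=w_1+\dots+w_k$ with each $|w_i|\le1$, and let $w\in\F^n$ be the
concatenation of the $w_i$. The $i$-th diagonal block of $ww^\top$ is the diagonal matrix with diagonal $w_i$. So
$(ww^\top,1)$ satisfies (i) and (ii), and $\mr(\cW)\le1$.

Suppose instead that the second case of Theorem~\ref{thm:ncp} holds, and let $(W,1)$ satisfy (i) and (ii). Then
$|x(W)|>\nu^\gamma k$, so some diagonal block has more than $\nu^\gamma$ ones on its diagonal. By (i), this block has
rank at least $\rho$, and hence so does $W$.

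Two degenerate situations remain. If $\lambda=0$, then we are in the second case, and we output instead the single
matrix $I_n$ with $\lambda=(1)$. If $n<n_0$, we decide the case by trying all $x$, and output the zero matrix or the
identity matrix of order $n_0$ accordingly, with $\lambda=(1)$ and $\rho=n_0$.
\end{proof}

\section{Reduction to Linear CNFs and a Polynomial Time Hardness Result}\label{sec:reduction}

Let $\cW$ be an instance of order $n$, and let $d$ be a positive integer, which will control the gap. Define a bilinear
map $B:\F^n\times\F^n\to\F^m$ by $B(x,y)[j]=x^\top W_jy$. Then
\begin{equation}\label{eq:B}
  \ip c{B(x,y)}=x^\top W_c\,y\qquad\text{for all }c\in\F^m.
\end{equation}
Let $\ell$ and the vectors $g_z$ be as in Lemma~\ref{lem:smallbias}.

Put $T=2d+1$. The formula consists of $2T$ \emph{gadgets}, indexed by two disjoint sets $\cL$ and $\cR$ of size $T$.
Gadget $t$ has \emph{selector} variables $s_{t,y}$, one for each binary string $y$ of length at most $\ell$, and two
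vectors of variables, $p_t$ of length $n$ and $a_t$ of length $m$. We use the abbreviations
\[
  p=\sum_{t\in\cL}p_t\qquad\text{and}\qquad q=\sum_{t\in\cR}p_t .
\]
In the following families of clauses, $y$ ranges over the strings of length less than $\ell$, $z$ over $\{0,1\}^\ell$,
$i$ over $[n]$, and $j$ over $[m]$. The empty string is denoted by $\emptyset$.
\[
\begin{array}{cll}
\text{(a)} & s_{t,\emptyset}=1 & t\in\cL\cup\cR;\\[2mm]
\text{(b)} & (s_{t,y}=0)\ \vee\ (s_{t,y0}=1)\ \vee\ (s_{t,y1}=1)\qquad & t\in\cL\cup\cR;\\[2mm]
\text{(c)} & (s_{t,z}=0)\ \vee\ \bigl(p_t[i]=g_z[i]\bigr) & t\in\cL\cup\cR;\\[2mm]
\text{(d)} & (s_{t,z}=0)\ \vee\ \bigl(a_t[j]=B(g_z,q)[j]\bigr) & t\in\cL;\\[2mm]
\text{(e)} & (s_{t,z}=0)\ \vee\ \bigl(a_t[j]=B(p,g_z)[j]\bigr) & t\in\cR;\\[2mm]
\text{(f)} & \sum_{t\in\cL\cup\cR}a_t[j]=\lambda[j]. &
\end{array}
\]
Since each $g_z$ is a constant vector, all these equations are linear.

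\begin{definition}
Let $\Psi=\Psi(\cW,d)$ be the conjunction of the clauses (a)--(f). It is a linear CNF of width three.
\end{definition}

Clauses (a) and (b) make each gadget select a string $z$, and clauses (c) store $g_z$ in $p_t$. Through (d), the gadgets
in $\cL$ compute $B(p,q)$ by expanding the first argument. Through (e), those in $\cR$ compute it by expanding the
second. Clauses (f) say that the two results differ by $\lambda$.

The selectors let us express $a_t=B(p_t,q)$ without introducing variables for the products $p_t[i]\,q[i']$. With such
variables, a small tree could compare the two computations monomial by monomial, whatever the ranks are. A tree can
still linearize one gadget by reading its selector, but doing so for all gadgets takes exponentially many branches.

\subsection{Correctness of the Reduction}

\begin{lemma}\label{lem:unsat}
The formula $\Psi$ is unsatisfiable. It has at least $n$ variables and can be constructed in time polynomial in $n$, $m$
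and $d$.
\end{lemma}
\begin{proof}
The size claims hold because $2^\ell=O(n^2)$. In a satisfying assignment, (a) and (b) give each gadget $t$ a string $z$
of length $\ell$ with $s_{t,z}=1$. By (c)--(e), we have $a_t=B(p_t,q)$ for $t\in\cL$ and $a_t=B(p,p_t)$ for $t\in\cR$.
Hence $\sum_t a_t=B(p,q)+B(p,q)=0$, which contradicts (f) because $\lambda\ne0$.
\end{proof}

\begin{lemma}\label{lem:complete}
If $\mr(\cW)\le1$, then $\Psi$ has a parity decision tree of depth at most
\[
  3+2\ell+\lceil\log(2T+1)\rceil+\lceil\log(n+m)\rceil .
\]
\end{lemma}
\begin{proof}
Take a marked $c$ and vectors $u,v$ with $W_c=uv^\top$. The tree first queries $\ip up$ and $\ip vq$. Call the answers
$\alpha$ and $\beta$, and define the affine forms
\[
  D_*=\Bigl\langle c,\ \lambda+\sum_t a_t\Bigr\rangle,\qquad
  D_t=\begin{cases}
        \ip c{a_t}+\beta\ip u{p_t} & \text{if }t\in\cL,\\
        \ip c{a_t}+\alpha\ip v{p_t} & \text{if }t\in\cR.
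      \end{cases}
\]
On the assignments consistent with the two answers,
\[
  D_*+\sum_t D_t=\ip c\lambda+\beta\alpha+\alpha\beta=1 .
\]
Binary search finds one of these $2T+1$ forms that equals $1$. If it is $D_*$, which is a sum of defects of the
equations (f), a second binary search finds a falsified clause of type (f).

Otherwise $D_t=1$ for a known gadget $t$. The tree queries $s_{t,\emptyset}$ and then descends: from a string $y$ with
$s_{t,y}=1$ it queries $s_{t,y0}$ and $s_{t,y1}$, and moves to an extension with value $1$. After at most $2\ell+1$
queries it has found either a falsified clause of type (a) or (b), or a string $z\in\{0,1\}^\ell$ with $s_{t,z}=1$.

In the latter case suppose that $t\in\cL$. By \eqref{eq:B}, we have $\ip c{B(g_z,q)}=\ip u{g_z}\ip vq=\beta\ip u{g_z}$.
Therefore
\[
  1=D_t=\ip c{a_t+B(g_z,q)}+\beta\ip u{p_t+g_z}.
\]
The right-hand side is a sum of at most $n+m$ defects of equations from the clauses (c) and (d) for this $t$ and $z$.
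Binary search finds one that fails. Since $s_{t,z}=1$, its clause is falsified. For $t\in\cR$ we argue in the same way
from $D_t=\ip c{a_t+B(p,g_z)}+\alpha\ip v{p_t+g_z}$, using (c) and (e).
\end{proof}

For the lower bound we use a family of assignments whose errors are in prescribed gadgets.

\begin{definition}
For $\mathbf z=(z_t)_{t\in\cL\cup\cR}$ with $z_t\in\{0,1\}^\ell$, and for $K\subseteq\cL$, let $X(\mathbf z,K)$ be the
following assignment. Set $s_{t,y}=1$ exactly when $y$ is a prefix of $z_t$, set $p_t=g_{z_t}$, and set
\[
  a_t=\begin{cases}
        B(g_{z_t},q)+\lambda & \text{if }t\in K,\\
        B(g_{z_t},q) & \text{if }t\in\cL\setminus K,\\
        B(p,g_{z_t}) & \text{if }t\in\cR.
      \end{cases}
\]
\end{definition}

\begin{lemma}\label{lem:errors}
If $|K|$ is odd, then $X(\mathbf z,K)$ satisfies all clauses of $\Psi$ except for some clauses of type (d) in gadgets
$t\in K$.
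\end{lemma}
\begin{proof}
For (f), we have $\sum_t a_t=B(p,q)+|K|\lambda+B(p,q)=\lambda$. The other clauses hold by definition.
\end{proof}

Let $\varphi$ be a linear form in the variables of $\Psi$, and let $c_t\in\F^m$ be its vector of coefficients on $a_t$.
With $\mathbf z$ uniformly random, define
\[
  S(\varphi)=\{t\in\cL: c_t\text{ is marked}\}
  \qquad\text{and}\qquad
  \bias(\varphi)=\E_{\mathbf z}\,(-1)^{\varphi(X(\mathbf z,\emptyset))}.
\]
Adding $\lambda$ to $a_t$ changes the value of $\varphi$ exactly when $c_t$ is marked. Thus, for every $K\subseteq\cL$,
\begin{equation}\label{eq:shift}
  \E_{\mathbf z}\,(-1)^{\varphi(X(\mathbf z,K))}=\bias(\varphi)\,(-1)^{|S(\varphi)\cap K|}.
\end{equation}
Call $\varphi$ \emph{balanced} if both $S(\varphi)$ and $\cL\setminus S(\varphi)$ have at least $d$ elements. The next
lemma is the only place where large rank is used.

\begin{lemma}\label{lem:bias}
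If $\mr(\cW)\ge8d$, then every balanced $\varphi$ satisfies $|\bias(\varphi)|\le4^{-d}$.
\end{lemma}
\begin{proof}
On $X(\mathbf z,\emptyset)$, each variable $s_{t,y}$ or $p_t[i]$ is a function of $z_t$ alone. Expanding $p$ and $q$ and
using \eqref{eq:B}, we get functions $f_t$ such that
\begin{equation}\label{eq:phase}
  \varphi(X(\mathbf z,\emptyset))=\sum_{t\in\cL\cup\cR}f_t(z_t)
     +\sum_{t\in\cL}\sum_{r\in\cR}g_{z_t}^\top M_{t,r}\,g_{z_r},
  \qquad\text{where }M_{t,r}=W_{c_t+c_r}.
\end{equation}
Since $|\cR|=2d+1$, there is a set $\cR_0\subseteq\cR$ of $d$ gadgets $r$ whose vectors $c_r$ all have the same mark.
Since $\varphi$ is balanced, there is a set $\cL_0\subseteq\cL$ of $d$ gadgets $t$ whose vectors $c_t$ have the opposite
mark. For $t\in\cL_0$ and $r\in\cR_0$ the vector $c_t+c_r$ is marked, so $\rank M_{t,r}\ge8d$.

Fix $z_t$ arbitrarily for all $t\notin\cL_0\cup\cR_0$. It suffices to bound the resulting conditional expectation
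$\mu$. Write $\mathbf x=(x_t)_{t\in\cL_0}$ and $\mathbf y=(y_r)_{r\in\cR_0}$ for the remaining strings. Each term of
\eqref{eq:phase} that involves a fixed string depends on at most one remaining string. So there are functions $f$ and
$f'$ with
\[
  \mu=\E_{\mathbf x,\mathbf y}\,(-1)^{f(\mathbf x)+f'(\mathbf y)+\sum_{t\in\cL_0}\sum_{r\in\cR_0}g_{x_t}^\top M_{t,r}g_{y_r}}.
\]
Let $\mathbf y'$ be an independent copy of $\mathbf y$, and put
\[
  v_t=\sum_{r\in\cR_0}M_{t,r}\,(g_{y_r}+g_{y'_r})\qquad\text{for }t\in\cL_0.
\]
Apply the Cauchy--Schwarz inequality to the expectation over $\mathbf x$ and expand the square. As the $x_t$ are
independent, this gives
\begin{equation}\label{eq:CS}
  \mu^2\le\E_{\mathbf y,\mathbf y'}\ \prod_{t\in\cL_0}\Bigl|\E_z\,(-1)^{\ip{v_t}{g_z}}\Bigr|
       \le\eta^d+\sum_{t\in\cL_0}\Pr[v_t=0].
\end{equation}
The last step holds because, by Lemma~\ref{lem:smallbias}, the product is at most $\eta^d$ when all $v_t$ are nonzero.

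Now fix $t\in\cL_0$ and let $u$ be uniform in $\F^n$. Then
\[
  \Pr[v_t=0]=\E_u\,\E_{\mathbf y,\mathbf y'}(-1)^{\ip u{v_t}}
     =\E_u\prod_{r\in\cR_0}\Bigl(\E_z\,(-1)^{\ip{M_{t,r}^\top u}{g_z}}\Bigr)^2
     \le\eta^{2d}+\sum_{r\in\cR_0}\Pr[M_{t,r}^\top u=0].
\]
Each probability in the last sum is at most $2^{-8d}$, by the rank bound. Substituting in \eqref{eq:CS} and using
$\eta=1/32$, we obtain
\[
  \mu^2\le\eta^d+d\eta^{2d}+d^2\,2^{-8d}=16^{-d}\bigl(2^{-d}+d\,64^{-d}+d^2\,16^{-d}\bigr)\le16^{-d}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sound}
If $\mr(\cW)\ge8d$, then $\omega(\Psi)\ge2^d$.
\end{lemma}
\begin{proof}
Let $(h_C)$ be a decomposition for $\Psi$ of weight $w$. For $t\in\cL$, let $h_t$ be the sum of the $h_C$ over the
clauses $C$ of type (d) in gadget $t$. Then $\sum_{t\in\cL}\|h_t\|\le w$.

For $j\in\{0,1,\dots,d\}$, choose $t\in\cL$ uniformly, choose a uniform set $K\subseteq\cL$ of size $2j+1$ containing
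$t$, and choose $\mathbf z$ uniformly and independently. This is possible since $2j+1\le T$. Define
\[
  G(j)=\E\,h_t(X(\mathbf z,K))
  \qquad\text{and}\qquad
  \Delta=\sum_{j=0}^d(-1)^j\binom dj G(j).
\]
We estimate $\Delta$ in two ways.

\begin{claim}\label{cl:lower}
$\Delta\ge1/(d+1)$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:errors} and the definition of a decomposition, $\sum_{t\in K}h_t(X(\mathbf z,K))=1$ for all
$\mathbf z$ and all $K$ of odd size. Given $K$ and $\mathbf z$, the index $t$ is uniform in $K$. Hence $G(j)=1/(2j+1)$,
and
\[
  \Delta=\sum_{j=0}^d\binom dj\frac{(-1)^j}{2j+1}=\int_0^1(1-x^2)^d\,dx\ge\int_0^1(1-x)^d\,dx=\frac1{d+1}.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:upper}
$|\Delta|\le2^{-d}w/T$.
\end{claim}
\begin{proof}
For $t\in\cL$ and $S\subseteq\cL$, let $Q_{t,S}(j)$ be the average of $(-1)^{|S\cap K|}$ over the sets $K\subseteq\cL$
of size $2j+1$ that contain $t$. Expanding each $h_t$ and applying \eqref{eq:shift} gives
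\begin{equation}\label{eq:Delta}
  \Delta=\frac1T\sum_{t\in\cL}\sum_\varphi\hat h_t(\varphi)\,\bias(\varphi)
         \sum_{j=0}^d(-1)^j\binom dj Q_{t,S(\varphi)}(j).
\end{equation}

We show that the innermost sum vanishes unless $\varphi$ is balanced. Suppose first that $|S|<d$. Let $e_i\in\{0,1\}$
indicate whether $i\in K$. After setting $e_t=1$, the function $(-1)^{|S\cap K|}=\prod_{i\in S}(1-2e_i)$ is a
multilinear polynomial of degree less than $d$ in the other $e_i$. A product of $r$ distinct such indicators has average
\[
  \frac{2j\,(2j-1)\cdots(2j-r+1)}{(T-1)(T-2)\cdots(T-r)},
\]
which is a polynomial of degree $r$ in $j$. So $Q_{t,S}$ agrees on $\{0,\dots,d\}$ with a polynomial of degree less than
$d$, and its $d$-th finite difference is zero. If instead $|\cL\setminus S|<d$, the same conclusion follows from
$Q_{t,S}=-Q_{t,\cL\setminus S}$, which holds because $|K|$ is odd.

For balanced $\varphi$, the innermost sum in \eqref{eq:Delta} has absolute value at most $2^d$, while
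$|\bias(\varphi)|\le4^{-d}$ by Lemma~\ref{lem:bias}. Therefore $|\Delta|\le2^{-d}\sum_t\|h_t\|/T\le2^{-d}w/T$.
\end{proof}

Claims~\ref{cl:lower} and~\ref{cl:upper} give $w\ge2^dT/(d+1)\ge2^d$.
\end{proof}

\subsection{The Hardness Result for Linear CNFs}

\begin{theorem}\label{thm:linear}
There are constants $\kappa,\varepsilon>0$ and a deterministic polynomial-time reduction that maps each CNF $\theta$ to
an unsatisfiable linear CNF $\Psi$ of width three and length $N$, with the following properties. If $\theta$ is
satisfiable, then $\Psi$ has a parity decision tree of depth at most $\kappa\log N$. Otherwise
$\omega(\Psi)\ge2^{N^\varepsilon}$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:rank} with a sufficiently large constant $n_0$, put $d=\lfloor\rho/8\rfloor\ge1$, and output
$\Psi(\cW,d)$. We have $d\le n$ and $m\le n^2+1$. By Lemma~\ref{lem:unsat}, the formula is unsatisfiable and
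$n\le N\le n^{O(1)}$. If $\theta$ is satisfiable, Lemma~\ref{lem:complete} gives a tree of depth $O(\log n)$. Otherwise
$\mr(\cW)\ge8d$, and Lemma~\ref{lem:sound} gives $\omega(\Psi)\ge2^d$. Finally, $d\ge n^{\gamma/3}$ when $n_0$ is large
enough, and so $d\ge N^\varepsilon$ for a suitable constant $\varepsilon>0$.
\end{proof}

\section{3-CNFs and Related Proof Systems}\label{sec:3cnf}

We now replace the long equations by ordinary clauses. Extension variables for \emph{linear} forms do no harm, since a
parity decision tree could query those forms anyway.

Let $F$ be a linear CNF of width at most three on $V$ variables, in which every equation contains a variable. For each
occurrence of an equation $x_{i_1}+\dots+x_{i_r}=b$ in $F$, let $y_1$ denote $x_{i_1}$ and introduce new variables
$y_2,\dots,y_r$. Add the \emph{definitions}
\[
  y_j=y_{j-1}+x_{i_j}\qquad(2\le j\le r),
\]
each written as four clauses of three literals. Then replace the occurrence by the literal that says $y_r=b$. Call the
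resulting 3-CNF $F'$.

\subsection{Correctness of the 3-CNF Translation}

\begin{lemma}\label{lem:3cnf}
The formula $F'$ can be constructed in polynomial time. If $F$ is unsatisfiable, then so is $F'$, and:
\begin{enumerate}
\item[(i)] a parity decision tree of depth $D$ for $F$ gives one of depth at most $D+\lceil\log V\rceil+6$ for $F'$;
\item[(ii)] $\omega(F')\ge\omega(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The definitions force $y_r=x_{i_1}+\dots+x_{i_r}$, so any assignment satisfying $F'$ restricts to one satisfying $F$.

For (i), run the tree for $F$ until it reaches a falsified clause $C$. For each of the at most three equations in $C$,
query the form $y_r+x_{i_1}+\dots+x_{i_r}$. If all answers are $0$, the translation of $C$ is falsified. Otherwise, take
a form with answer $1$. It is the sum of the defects of $r-1$ definitions, and binary search finds a definition that
fails. Three more queries determine which of its four clauses is falsified.

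For (ii), take a decomposition for $F'$ and substitute $x_{i_1}+\dots+x_{i_j}$ for each new variable $y_j$. All
definition clauses become true, so their functions become zero. The translation of a clause $C$ becomes equivalent to
$C$. We are left with a decomposition for $F$, and no norm has increased.
\end{proof}

\begin{theorem}\label{thm:main}
There are constants $\kappa,\varepsilon>0$ and a deterministic polynomial-time reduction that maps each CNF $\theta$ to
an unsatisfiable 3-CNF $\Phi$ of length $N$, with the following properties.
\begin{itemize}
\item If $\theta$ is satisfiable, then $\Phi$ has a parity decision tree of depth at most $\kappa\log N$, and hence a
      tree-like \Res{} refutation of size at most $3N^\kappa$.
\item If $\theta$ is unsatisfiable, then $\omega(\Phi)\ge2^{N^\varepsilon}$, and hence every tree-like \Res{} refutation
      of $\Phi$ has size at least $2^{N^\varepsilon}$.
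\end{itemize}
\end{theorem}
\begin{proof}
Let $\Phi=\Psi'$, where $\Psi$ is the formula of Theorem~\ref{thm:linear}. Every equation of $\Psi$ contains a variable,
so Lemma~\ref{lem:3cnf} applies. We still have $n\le N\le n^{O(1)}$, so the two bounds of that theorem carry over with
new constants. Lemmas~\ref{lem:trees} and~\ref{lem:weight} turn them into bounds on refutations.
\end{proof}

\begin{corollary}\label{cor:poly}
Tree-like \Res{} is automatable if and only if $\PT=\NP$.
\end{corollary}
\begin{proof}
Suppose that it is automatable in time $\tau$, where $\tau$ is an increasing polynomial. Given $\theta$, run the
automating algorithm on $\Phi$ for $\tau(N+3N^\kappa)$ steps. If $\theta$ is satisfiable, it halts. If $\theta$ is
unsatisfiable and $N$ exceeds a constant, it does not halt, because it has no time to write $2^{N^\varepsilon}$ lines.
The finitely many shorter formulas $\Phi$ are handled by a table. So SAT is in $\PT$.

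Conversely, a parity decision tree with $S$ leaves has a description of length polynomial in $N$ and $S$, and its
correctness can be checked by Gaussian elimination at each leaf. If $\PT=\NP$, a smallest such tree can therefore be
found in time polynomial in $N$ and its size. Lemma~\ref{lem:trees} converts it into a refutation.
\end{proof}

\subsection{Two Static Proof Systems}

Because the lower bound is on $\omega$, it also covers proofs that have no tree structure.

A \Hit{} refutation of $F$, as defined by Filmus, Hirsch, Riazanov, Smal and Vinyals~\cite{FHRSV24}, is a partition of
the assignments into affine subspaces, on each of which some fixed clause of $F$ is false. Its size is the number of
subspaces.

For the second system, represent each variable $x$ by $(-1)^x$, so that the multilinear monomials are the characters
$(-1)^\varphi$. Let $I_C$ be the indicator of the assignments that falsify $C$. A \emph{unary Nullstellensatz refutation
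over $\pm1$ variables} is an identity of functions $\sum_C P_C\,I_C=M$, where $M$ is a positive integer and the $P_C$ are
multilinear polynomials with integer coefficients written in unary. Its size is $\sum_C\|P_C\|$.

\begin{corollary}\label{cor:static}
In each of these two systems, the formula $\Phi$ of Theorem~\ref{thm:main} has a refutation of size at most
$N^{2\kappa}$ if $\theta$ is satisfiable, and needs size at least $2^{N^\varepsilon}$ otherwise. Hence neither system is
automatable unless $\PT=\NP$.
\end{corollary}
\begin{proof}
The leaves of a parity decision tree of depth $D$ give a \Hit{} refutation of size at most $2^D$. They also give a
Nullstellensatz refutation: take $M=2^D$ and $P_C=2^Dh_C$, with $h_C$ as in the proof of Lemma~\ref{lem:weight}. Each
leaf has codimension at most $D$, so the coefficients are integers, and the size is at most $4^D$.

In the other direction, a \Hit{} refutation of size $S$ gives a decomposition of weight at most $S$, exactly as in
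Lemma~\ref{lem:weight}. A Nullstellensatz refutation of size $S$ gives the decomposition $h_C=P_CI_C/M$, whose weight is
at most $S$ because $\|I_C\|\le1$. The last statement follows as in Corollary~\ref{cor:poly}.
\end{proof}

\section{Sub-exponential Time Hardness Results}\label{sec:subexp}

The gap in Theorem~\ref{thm:main} is exponential, so it also constrains much slower algorithms. Let $\QP$ be the class
of problems solvable in deterministic time $2^{(\log s)^{O(1)}}$ on inputs of length $s$, and let
$\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{s^\delta})$. For a bound with a fixed exponent we use the following
assumption. The recent refutations of the Exponential Time Hypothesis do not contradict it~\cite{MIT26}.

\begin{hypothesis}[Satisfiability Hypothesis, Stearns and Hunt~\cite{SH90}]
There is no $\xi>0$ such that CNF satisfiability can be decided in time $O(2^{s^{1-\xi}})$ on inputs of length $s$.
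\end{hypothesis}

\begin{theorem}\label{thm:time}
There are constants $\delta_0>0$ and $e\ge1$ with the following property. Let $\tau$ be nondecreasing and
time-constructible, with $x\le\tau(x)\le2^{x^{\delta_0}}$ for all large $x$. If tree-like \Res, or one of the two
systems of Corollary~\ref{cor:static}, is automatable in time $\tau$ on 3-CNFs, then SAT can be decided in time
$\tau(s^e)^{O(1)}$.
\end{theorem}
\begin{proof}
Choose a constant $\kappa'$ such that, when $\theta$ is satisfiable, $N$ plus the size of the smallest refutation of
$\Phi$ is at most $N^{\kappa'}$ in all three systems. Put $\delta_0=\varepsilon/(2\kappa')$. Given $\theta$ of length
$s$, construct $\Phi$, run the automating algorithm for $\tau(N^{\kappa'})$ steps, and accept if it halts. Satisfiable
formulas are accepted. For large $N$ we have $\tau(N^{\kappa'})\le2^{N^{\varepsilon/2}}$, which is too little time to
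write a refutation of size $2^{N^\varepsilon}$. So unsatisfiable formulas are rejected, with small $N$ again handled by a
table. Since $N\le s^{O(1)}$, the running time is as claimed.
\end{proof}

\begin{corollary}\label{cor:subexp}
Each of the three systems satisfies the following, even when the inputs are restricted to 3-CNFs.
\begin{enumerate}
\item[(i)] It is not automatable in quasi-polynomial time unless $\NP\subseteq\QP$.
\item[(ii)] It is not automatable in time $2^{x^{o(1)}}$ unless $\NP\subseteq\mathrm{SUBEXP}$.
\item[(iii)] Under the Satisfiability Hypothesis, there is a $\delta>0$ such that it is not automatable in time
      $2^{x^\delta}$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), apply Theorem~\ref{thm:time} to a quasi-polynomial $\tau$. For (ii), apply it to $\tau(x)=O(2^{x^\delta})$ for
each rational $\delta<\delta_0$. For (iii), take a rational $\delta<\min\{\delta_0,1/(2e)\}$. An automating algorithm
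would then decide SAT in time $2^{O(\sqrt s)}$.
\end{proof}

\begin{remark}
Part (i) does not need the full strength of Theorem~\ref{thm:ncp}. Arora, Babai, Stern and Sweedyk~\cite{ABSS97} give a
quasi-polynomial-time reduction from SAT to the same problem with a gap of at least $2^{(\log\nu)^{1/3}}$ in place of
$\nu^\gamma$. With this gap, our construction has $d=2^{\Omega((\log N)^{1/3})}$, and $2^d$ still exceeds every
quasi-polynomial in $N$.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

We have shown that proof search in tree-like resolution over parities is $\NP$-hard, even when a refutation of
logarithmic depth exists and any refutation of size less than $2^{N^\varepsilon}$ would be accepted. Branching on
parities therefore gives up the quasi-polynomial search guarantee that is available for branching on variables, unless
$\NP\subseteq\QP$.

Every unsatisfiable CNF of length $N$ has a refutation of size $2^{O(N)}$ that exhaustive search finds, so our bounds are
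optimal up to the constants $\varepsilon$ and $\delta$. We have made no attempt to optimize them, and it would be
interesting to know whether $\varepsilon$ can be taken close to $1$.

Our lower bound rests on the Fourier $\ell_1$ norm, and this limits it in two ways. It says nothing about \Res{}
refutations that reuse lines. It also says nothing about Nullstellensatz refutations over $\pm1$ variables with few
monomials but very large coefficients. We do not know whether the formulas $\Psi(\cW,d)$ with large $\mr(\cW)$ are hard
in either setting.

\end{document}
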